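# A Dichotomy for the Verification of Data-Aware Processes via Array-Based Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calvanese, Ghilardi, Gianola, Montali and Rivkin verify safety of relational artifact systems by backward search, and prove that the search terminates in tree-like settings. Under their standing assumptions, we determine exactly which database theories and formats of artifact relations make it terminate on all systems: the theory must be locally finite, and the stored records must not form a configuration called a grid. For locally finite theories, and so for all acyclic schemas, safety is undecidable in every other case. The main step shows that a homogeneous structure in a finite relational language has well-quasi-ordered labelled substructures if and only if it is monadically NIP. The proof also settles Lasota's WQO Dichotomy Conjecture for Petri nets with data.

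## 1 Introduction

An artifact system queries a read-only database (DB) and updates a working memory. It is safe if no DB instance lets it reach a bad state. Calvanese et al. [4] formalized such systems as *Relational Artifact Systems* (RASs), and used model completions to make backward search effective and partially correct [4, Theorem 4.2]. They proved termination in three cases. One requires the transitions to be local [4, Theorem 5.2]. The other two allow arbitrary transitions: acyclic schemas without artifact relations [4, Theorem 5.1] (compare [2]), and tree-like settings [4, Theorem 5.3]. Later work enriched the actions [10] and the properties [11]. To our knowledge, only sufficient conditions for termination have been given.

A parallel line of research asks whether well-quasi-orders (wqos) are the only source of decidability. Lasota [12] conjectured that a homogeneous data domain either has well-quasi-ordered labelled substructures, or makes the standard problems for Petri nets undecidable. This was known for graphs, directed graphs and strongly homogeneous 3-graphs [13]. Extending a question of Macpherson, Braunfeld and Laskowski [3, Conjecture 1] conjectured that wqo is governed by monadic NIP. For hereditary classes of graphs, recent work shows that labelled wqo implies bounded clique-width [8], and characterizes labelled wqo under bounded clique-width [7].

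The *first contribution* of this paper is a structure theorem in arbitrary arity (Theorem 3.6). A homogeneous structure in a finite relational language is labelled wqo exactly when it is monadically NIP, and exactly when it has no grid. For finite languages, this proves the implication from monadic NIP to wqo conjectured in [3].

The *second contribution* is a necessary and sufficient condition for termination of backward search, with matching undecidability (Theorem 4.1). It allows relations of any arity and all the DB theories admitted in [4]. Over an acyclic schema, if any algorithm decides safety for a given format of artifact relations, then backward search does.

The *third contribution* makes the condition checkable. It is decidable for finite theories over acyclic signatures (Proposition 3.5). With only keys and foreign keys, it can be read off the schema graph (Corollary 4.2).

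The *fourth contribution* is a proof of Lasota's conjecture (Corollary 4.3).

Full proofs are in the appendices.

## 2 Preliminaries

Types are quantifier-free. We write $\bar x\equiv_B\bar y$ when $\bar x$ and $\bar y$ have the same type over $B$, and omit $B$ if it is empty.

**DB schemas.** A *DB schema* $\langle\Sigma,T\rangle$ consists of a finite multi-sorted signature with constants, unary functions and relations of any arity, together with a universal theory. These are the extended schemas of [4]. Every sort has a constant $\mathtt{undef}$. A *DB instance* is a model of $T$ whose identifier sorts are finite.

The graph $G(\Sigma)$ has the sorts as nodes and the function symbols as edges. The theory is *locally finite* if, up to $T$-equivalence, there are finitely many terms in each finite set of variables. This holds if $\Sigma$ is *acyclic*, meaning that $G(\Sigma)$ is. We keep the standing assumption of [4].

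**Assumption 2.1.** $T$-satisfiability of conjunctions of literals is decidable, and each satisfiable conjunction holds in a DB instance. Moreover, $T$ has a model completion: a theory $T^*\supseteq T$ with the same satisfiable conjunctions and with effective quantifier elimination.

**Artifact systems.** A RAS has variables $\bar x$ of sorts of $\Sigma$, additional *artifact sorts*, and *components* $\bar a$, which are function variables from artifact sorts to sorts of $\Sigma$. An artifact sort with its components is an *artifact relation*. The initial formula $\iota$ sets all variables and components to constants. The transition formula $\tau$ is a disjunction of formulae
$$\exists\bar e\,\Big(\gamma(\bar e,\bar x,\bar a)\wedge\bigwedge_i x_i'=F_i(\bar e,\bar x,\bar a)\wedge\bigwedge_j a_j'=\lambda y.G_j(y,\bar e,\bar x,\bar a)\Big),$$
where $\gamma$ is quantifier-free and $F_i,G_j$ are defined by quantifier-free cases. A *state formula* is existential, with quantifiers over artifact sorts only. The *safety problem* asks, for a RAS and a state formula $\upsilon$, whether $\upsilon$ is unreachable over all DB instances.

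*Backward search* sets $\phi_0=\upsilon$ and computes state formulae $\phi_{n+1}$ that are $T^*$-equivalent to the $\tau$-preimage of $\phi_n$. It stops when $\iota\wedge\phi_n$ is $T$-satisfiable, or when $\phi_n\wedge\bigwedge_{j<n}\neg\phi_j$ is not. Each step is effective and each answer is correct [4, Theorem 4.2].

**Homogeneous structures.** A countable structure in a finite relational language is *finitely homogeneous* if every isomorphism between finite substructures extends to an automorphism. Its theory then eliminates quantifiers.

The structure *admits wqo* if, for every wqo $Q$, its finite substructures labelled by $Q$ form a wqo. Here $(A,\lambda)\le(A',\lambda')$ if some embedding $f:A\to A'$ satisfies $\lambda(x)\le\lambda'(f(x))$ for all $x$.

A theory is *monadically NIP* if no expansion of a model by unary predicates has the independence property. We use the following result.

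**Theorem 2.2** ([3, Theorem 1.1, as corrected]). *For a complete theory with infinite models, the following are equivalent.*

1. *It is monadically NIP.*
2. *It does not admit coding on tuples: no model has tuples $\bar a_i,\bar b_j$ and elements $c_{ij}$ $(i,j\in\mathbb N)$ such that, for some formula $\varphi$ with parameters, $\varphi(\bar a_i,\bar b_j,c_{kl})$ holds exactly when $(i,j)=(k,l)$.*
3. *It is dp-minimal and has endless indiscernible triviality.*

We use the two properties in item 3 in the following standard forms (see [17] for the first).

- **(D)** Given two mutually indiscernible sequences and one element, at least one of the sequences is indiscernible over that element.
- **(T)** An indiscernible sequence without endpoints that is indiscernible over each element of a set is indiscernible over the set.

## 3 Grids in Read-only Database Schemas

We classify systems by their schema and by what they may store.

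**Definition 3.1.** A *format* $F$ is a finite set of nonempty lists of sorts. An *$F$-record* of a model is a tuple whose list of sorts is in $F$. An *$F$-RAS* is a RAS in which the target sorts of the components of each artifact relation form a list in $F$.

An $F$-RAS may have any number of artifact relations, variables of all sorts, and arbitrary transitions. The format $\emptyset$ gives the *simple* artifact systems of [4].

The obstruction to decidability is an indiscernible version of the coding configurations of [3].

**Definition 3.2.** A *grid* over a finite tuple $\bar p$ consists of finite tuples $\bar a_i,\bar b_j$ and elements $c_{ij}$ $(i,j\in\mathbb Q)$ such that:

- **(G1)** for all strictly increasing $g,h:\mathbb Q\to\mathbb Q$, replacing $\bar a_i,\bar b_j,c_{ij}$ by $\bar a_{g(i)},\bar b_{h(j)},c_{g(i)h(j)}$ preserves types over $\bar p$;
- **(G2)** $c_{00}\bar a_0\bar b_0\not\equiv_{\bar p}c_{00}\bar a_1\bar b_0$ and $c_{00}\bar a_0\bar b_0\not\equiv_{\bar p}c_{00}\bar a_0\bar b_1$.

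An *$F$-grid* of $T$ is defined in the same way in a model of $T$, except that the $c_{ij}$ and the entries of $\bar a_i,\bar b_j$ are $F$-records. The parameters $\bar p$ may have any sorts.

Without relation symbols, a grid amounts to two independent attributes of one record.

**Proposition 3.3.** *Let $\Sigma$ have no relation symbols. Then $T$ has an $F$-grid if and only if there are terms $u,v$ and $F$-records $c_{ij}$ $(i,j\in\mathbb N)$, with a common list of sorts and in one model of $T$, such that*
$$u(c_{ij})=u(c_{kl})\iff i=k,\qquad v(c_{ij})=v(c_{kl})\iff j=l.$$

**Example 3.4.** Take functions $\mathit{dept}:\mathsf{Emp}\to\mathsf{Dept}$, $\mathit{site}:\mathsf{Emp}\to\mathsf{Site}$ and $\mathit{loc}:\mathsf{Dept}\to\mathsf{Site}$, and let $F=\{(\mathsf{Emp})\}$. This setting is not tree-like. For $T=\emptyset$, the terms $\mathit{dept}$ and $\mathit{site}$ give a grid. Under the axiom $\forall x\ \mathit{site}(x)=\mathit{loc}(\mathit{dept}(x))$, one of any two terms determines the other, so there is no grid. ◁

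**Proposition 3.5.** *Given an acyclic $\Sigma$, a finite $T$ and a format $F$, it is decidable whether $T$ has an $F$-grid.*

The main model-theoretic result is that grids are the only obstruction to wqo.

**Theorem 3.6.** *For a finitely homogeneous structure $R$, the following are equivalent.*

1. *$R$ has no grid.*
2. *The theory of $R$ is monadically NIP.*
3. *$R$ admits wqo.*
4. *For every finite set of labels, the labelled finite substructures of $R$ form a wqo under label-preserving embeddings.*

*Proof sketch.* Under (D) and (T), each indiscernible sequence determines a cut across which only finitely many types interact. Such cuts give tree decompositions of bounded width. These can be chosen so that every long chain of nodes yields a set that embeds in one of its ancestors, respecting their interaction with the outside. A minimal bad sequence argument then gives wqo (Appendix B). Conversely, a grid contains a sequence of tuples with a recognizable successor relation, which gives an antichain (Appendix C). ∎

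## 4 Termination and Undecidability Results for RASs

**Theorem 4.1.** *Let $\langle\Sigma,T\rangle$ satisfy Assumption 2.1, and let $F$ be a format.*

- **(a)** *Backward search terminates for all $F$-RASs and all safety formulae if and only if $T$ is locally finite and has no $F$-grid.*
- **(b)** *If $T$ has an $F$-grid, safety of $F$-RASs is undecidable, even for systems that only read and insert single records.*
- **(c)** *If $T$ is not locally finite and every sort occurs in $F$, safety of $F$-RASs is undecidable.*

*Hence, if $T$ is locally finite or every sort occurs in $F$, safety of $F$-RASs is decidable if and only if backward search decides it.*

*Proof sketch.* If $T$ is locally finite, the records of a countable model of $T^*$ form a finitely homogeneous structure over the values of the variables. Without a grid, Theorem 3.6 makes the configurations a wqo. With a grid, a system can build and check arbitrarily long successor chains, and use them as counters. See Appendix D. ∎

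**Keys and foreign keys.** For the basic theories of [4], the boundary is explicit. A similar boundary is known for freeze LTL with ordered attributes [5].

**Corollary 4.2.** *Let $\Sigma$ have no relation symbols. Let $T$ be empty, or consist of the axioms $\forall x\,(x=\mathtt{undef}\leftrightarrow f(x)=\mathtt{undef})$ for all function symbols $f$. Safety of $F$-RASs is decidable if and only if:*

1. *$\Sigma$ is acyclic;*
2. *every list in $F$ has length one;*
3. *every sort reachable in $G(\Sigma)$, in zero or more steps, from a sort in $F$ has at most one outgoing edge.*

**Petri nets with data.** In these nets, tokens carry elements of a fixed structure, and transitions constrain the consumed and produced elements by a formula [12, 13]. If the structure is finitely homogeneous, admits wqo, and has a decidable class of finite substructures, then coverability, termination and boundedness are decidable [12]. We obtain the conjectured converse.

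**Corollary 4.3.** *If a finitely homogeneous structure $R$ does not admit wqo, then coverability, termination and boundedness are all undecidable for Petri nets with data $R$.*

## 5 Conclusion

We have characterized termination of backward search for every schema satisfying the assumptions of [4] and every format. The characterization of decidability leaves one case open. If $T$ is not locally finite, has no $F$-grid, and some sort is missing from $F$, then backward search can diverge, but we do not prove undecidability in general. Our results concern unrestricted transitions, so restrictions such as locality remain useful when a grid is present. We give no complexity bounds.

## A Proofs of Propositions 3.3 and 3.5

A coding on tuples by a quantifier-free formula yields a grid in an elementary extension. Indeed, the product Ramsey theorem and compactness give an array satisfying (G1) and the same coding condition, and that condition implies (G2). The same holds for records.

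**Proof of Proposition 3.3.** Given $u,v,c_{ij}$, put $\bar a_i=c_{i0}$ and $\bar b_j=c_{0j}$. The formula $u(z)=u(x)\wedge v(z)=v(y)$ is then a coding, so there is a grid.

Conversely, take a grid. By (G1), an atom witnessing the first half of (G2) must mention both $c$ and $\bar a$. It therefore has the form $u(c)=s(\bar a)$. The values $s(\bar a_i)$ are not all equal, so by (G1) they are pairwise distinct. The equation $u(c_{00})=s(\bar a_1)$ would also give $u(c_{00})=s(\bar a_2)$, so it is false. Hence $u(c_{00})=s(\bar a_0)$, and $u(c_{ij})=s(\bar a_i)$ for all $i,j$. The term $v$ is obtained symmetrically. ∎

**Proof of Proposition 3.5.** Let $r\ge2$ bound the arities. Two atoms witness (G2), so we may assume that $\bar p,\bar a_i,\bar b_j$ have length at most $2r$. Let $q\ge r$ bound the number of variables in the axioms of $T$ and of equality.

Consider finite grids, indexed by $\{0,\dots,q\}$, with (G1) required for partial increasing maps. By acyclicity, their existence amounts to $T$-satisfiability of one of finitely many quantifier-free formulae. This is decidable by finite Herbrand instantiation.

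A grid restricts to a finite grid. Conversely, given a finite grid, introduce constants for $\bar p$ and for the components of a $\mathbb Q$-indexed array. Declare a ground atom true if it holds in the finite grid after an increasing renaming of indices. This is well defined by (G1). Functions are unary, so each ground instance of an axiom uses at most $q$ indices in each direction, and is therefore true. Herbrand's theorem gives a model of $T$ with a grid. ∎

## B Proof of Theorem 3.6: from monadic NIP to wqo

If $R$ is finite, items 2–4 are clear and item 1 follows from Appendix C. Let $R$ be infinite.

For 1⇒2, suppose that $R$ is not monadically NIP. Theorem 2.2, quantifier elimination and Appendix A give a grid in an elementary extension. The grid is countable, so it embeds in $R$.

We now prove 2⇒3. Work in a sufficiently saturated and strongly homogeneous elementary extension $\mathbb U$ of $R$, where (D) and (T) hold. Let $r\ge2$ bound the arities. The type of a tuple over any set is determined by the types of the $r$-tuples of its entries.

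### B.1 Width and supports

Fix a finite $A\subseteq\mathbb U$, and write $X^c=A\setminus X$. For $X\subseteq Z\subseteq A$, let $w(X|Z)$ be the number of types over $Z^c$ of $r$-tuples from $X$. The *width* of $X$ is $w(X)=w(X|X)$. Note that $w(X|Z)\le w(Y)$ whenever $X\subseteq Y\subseteq Z$.

- A set $W\subseteq X^c$ *supports* $X$ if $\bar x\equiv_W\bar x'$ implies $\bar x\equiv_{X^c}\bar x'$ for all tuples from $X$.
- $X$ is a *module* of $Z$ if $Z^c$ supports $X$, that is, $w(X)=w(X|Z)$. This is a relative form of Fraïssé's intervals [6].
- $X$ is *full* in $Z$ if $w(X|Z)=w(Z)$.

A module of $Z$ has width at most $w(Z)$, and it is full in $Z$ if equality holds.

**Lemma B.1.**

1. *If $W$ supports $X$ and $V$ supports $Z$, then $W\cup(V\cap X)$ supports $X\cap Z$. In particular, if $Z$ has a support disjoint from $X$, then $X\cap Z$ is a module of $X$.*
2. *If $V$ is full in $X$, then $V$ supports $X^c$.*
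3. *If $w(X)\le n$, then $X$ and $X^c$ have supports of size at most $rn^2$. Conversely, $w(X)$ is bounded in terms of the size of any support.*
4. *If $X\cap Z$ is full in $X$, then $w(X\cup Z)\le w(Z)$. If equality holds, $Z$ is a module of $X\cup Z$.*

*Proof.* (1) Let $\bar x,\bar x'$ from $X\cap Z$ have the same type over $W\cup(V\cap X)$, and let $\bar v$ list $V\cap X$. The tuples $\bar x\bar v$ and $\bar x'\bar v$ lie in $X$ and have the same type over $W$, hence over $X^c$. Thus $\bar x\bar y\equiv_V\bar x'\bar y$ for every $\bar y$ from $Z\setminus X$. These tuples lie in $Z$, so they have the same type over $Z^c$. Since $(X\cap Z)^c=(Z\setminus X)\cup Z^c$, we are done.

(2) Let $\bar y\equiv_V\bar y'$ be tuples from $X^c$. For $\bar x\in X^r$, choose $\bar x^*\in V^r$ with $\bar x^*\equiv_{X^c}\bar x$. Then $\bar x\bar y\equiv\bar x^*\bar y\equiv\bar x^*\bar y'\equiv\bar x\bar y'$.

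(3) For $X$, take the parameters of one distinguishing atom for each pair of types. For $X^c$, take one representative of each type and use (2). The converse holds because the language is finite.

(4) In an $r$-tuple from $X\cup Z$, replace the part in $X$ by a tuple from $X\cap Z$ of the same type over $X^c$. The result lies in $Z$ and has the same type over $(X\cup Z)^c$. Hence $w(X\cup Z)=w(Z|X\cup Z)\le w(Z)$. ∎

### B.2 Cuts from indiscernible sequences

A *$\mathbb Q$-sequence* is an indiscernible sequence $I=(\bar d_t)_{t\in\mathbb Q}$ of finite tuples. Its type is determined by that of $r$ increasing terms. So for each $m$ there are finitely many $\mathbb Q$-sequences of $m$-tuples, up to automorphism.

Moreover, *every sufficiently long finite indiscernible sequence $\bar d_1,\dots,\bar d_\ell$ of $m$-tuples extends to a $\mathbb Q$-sequence.* Indeed, there are finitely many possible types of the first $r$ terms. By compactness, each either occurs in a $\mathbb Q$-sequence or occurs only in indiscernible sequences of bounded length.

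Let $N(I)$ be the set of elements over which $I$ is not indiscernible. By (T), $I$ is indiscernible over $\mathbb U\setminus N(I)$.

**Lemma B.2.** *For every $m$ there is $n(m)$ such that, for every $\mathbb Q$-sequence $I$ of $m$-tuples, the $r$-tuples from $N(I)$ have at most $n(m)$ types over $\mathbb U\setminus N(I)$.*

*Proof.* It suffices to prove finiteness for each $I$. Suppose that $\bar x_n\in N(I)^r$ $(n\in\mathbb N)$ have pairwise distinct types over a countable $B\subseteq\mathbb U\setminus N(I)$.

For each entry of $\bar x_n$, two increasing $r$-tuples of terms witness its membership in $N(I)$. Apply to $\bar x_n$ an automorphism that fixes $B$ pointwise and moves $I$ by an order automorphism of $\mathbb Q$. In this way we may assume that $\bar d_1,\dots,\bar d_{2r^2}$ fails to be indiscernible over each entry of each $\bar x_n$. This is a first-order condition over $I$.

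Pass to a subsequence whose types over $B$ converge to a type $q$ different from all of them. Choose $\bar y_n\in B^r$ over which the type of $\bar x_n$ differs from $q$. After thinning, $\bar x_{n'}$ agrees with $q$ over $\bar y_n$ for all $n'>n$. Thus $\bar x_n\bar y_n\not\equiv\bar x_{n'}\bar y_n$ for $n<n'$.

By Ramsey's theorem and compactness, there is a sequence $(\bar x_s\bar y_s)_{s\in\mathbb Q}$, indiscernible over $I$, with the same properties. In particular, $I$ is indiscernible over all the $\bar y_s$, and every entry of $\bar x_0$ lies in $N(I)$. So $I$ and $(\bar y_s)$ are mutually indiscernible, and
$$\bar x_0\bar y_0\not\equiv\bar x_1\bar y_0\equiv\bar x_0\bar y_{-1}.$$
By (T), $(\bar y_s)$ fails to be indiscernible over some single entry of $\bar x_0$. So does $I$, which contradicts (D). ∎

For an open real interval $J$, let $I_J$ be the restriction of $I$ to $J\cap\mathbb Q$, and put $N_J=N(I_J)$. By (T):

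> (†) $I_J$ is indiscernible over $\mathbb U\setminus N_J$, a set that contains the entries of all $\bar d_t$ with $t\notin J$.

The first part of the next lemma is in the spirit of the linear decompositions of [16, 3].

**Lemma B.3.**

1. *Each $x\in N(I)$ has a position $\pi(x)\in\mathbb R$ such that $x\in N_J$ if and only if $\pi(x)\in J$.*
2. *Let $J\subseteq\Omega$ be bounded open intervals. Tuples from $N_J$ with the same type over $\mathbb U\setminus N_\Omega$ have the same type over $\mathbb U\setminus N_J$.*

*Proof.* (1) Call $t\in\mathbb R$ critical if $x\in N_J$ for all $J\ni t$. Disjoint intervals give mutually indiscernible sequences, so by (D) at most one point is critical.

If $J$ contains no critical point, it is covered by open intervals $J'$ with $x\notin N_{J'}$. Any two increasing tuples of equal length in $J\cap\mathbb Q$ are connected by finitely many order-preserving steps, each moving one index within one $J'$. By (†), these steps preserve the type over $x$. Hence $x\notin N_J$. The case $J=\mathbb R$ shows that a critical point exists.

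(2) Let $\bar x,\bar x'$ be the tuples. Choose rationals $u<v$ in $J$ such that their entries have positions in $(u,v)$. Take an order automorphism $g$ of $\mathbb Q$ that fixes $[u,v]$ pointwise and whose extension to $\mathbb R$ satisfies $g(J)\supseteq\Omega$. By (†) for $(-\infty,u)$ and $(v,\infty)$, some automorphism $\sigma$ fixes $\bar x\bar x'$ and sends each $\bar d_t$ to $\bar d_{g(t)}$. If $\bar y$ avoids $N_J$, then $\sigma\bar y$ avoids $N_\Omega$. Hence $\bar x\bar y\equiv\bar x\,\sigma\bar y\equiv\bar x'\sigma\bar y\equiv\bar x'\bar y$. ∎

### B.3 Linked decompositions

A *decomposition* of a nonempty $A$ is a rooted binary tree of nonempty subsets of $A$. Its root is $A$, its leaves are singletons, and each inner node is the disjoint union of its two children. Its width is the largest width of a node.

The next proof follows the usual pattern of splitting a boundary by a small cut, as in [15].

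**Lemma B.4.** *There is $K$ such that every nonempty finite $A$ has a decomposition of width at most $K$.*

*Proof.* Let $k=r\,n(1)^2$. By Ramsey's theorem, there is $K_0$ such that any $K_0$ distinct elements include distinct $d_1,\dots,d_{2k+2}$ that extend to a $\mathbb Q$-sequence. The set $A$ has empty support. By Lemma B.1(3), it suffices to split each $X$ with $|X|\ge2$ and a support of size at most $K_0$ into two nonempty sets with such supports.

Let $W$ be a smallest support of $X$. If $|W|<K_0$, take any $x\in X$. Then $\emptyset$ supports $\{x\}$, and $W\cup\{x\}$ supports $X\setminus\{x\}$.

If $|W|=K_0$, find the sequence inside $W$ and put $Z=A\cap N_{(-\infty,k+3/2)}$. This set contains $d_1,\dots,d_{k+1}$ and misses $d_{k+2},\dots,d_{2k+2}$. By Lemmas B.2 and B.1(3), both $Z$ and $Z^c$ have supports of size at most $k$. By Lemma B.1(1), both $Z\cap X$ and $Z^c\cap X$ have supports of size at most $k+K_0-(k+1)<K_0$. So neither equals $X$, and both are nonempty. ∎

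Call $Y$ *tight* for $(X,Z)$ if $X\subseteq Y\subseteq Z$ and $w(Y)=w(X|Z)$. Both $w(Y|Z)$ and $w(X|Y)$ lie between $w(X|Z)$ and $w(Y)$. So a tight $Y$ is a module of $Z$, and $X$ is full in $Y$.

A decomposition is *linked* if, for all nodes $X\subseteq Z$, some node is tight for $(X,Z)$ whenever some set is. The following proof adapts the extremal arguments of [18, 9, 1], with Lemma B.1 in place of submodularity.

**Lemma B.5.** *Every nonempty finite $A$ has a linked decomposition of width at most $K$.*

*Proof.* Let $\nu_l$ count the nodes of width at least $l$, and let $\varepsilon_l$ count the parent–child pairs of such nodes. Among decompositions of width at most $K$, choose $\mathcal T$ with $(\nu_K,\varepsilon_K,\dots,\nu_1,\varepsilon_1)$ lexicographically least.

Suppose that nodes $X\subseteq Z$ have a tight set but no tight node. Put $k=w(X|Z)$. All nodes from $X$ to $Z$, inclusive, have width greater than $k$.

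Two sets *cross* if they meet and neither contains the other. Choose a tight $Y$ that crosses as few nodes as possible. A node $C$ crossed by $Y$ lies in $Z$, and either contains $X$ or is disjoint from $X$. Put $C^\circ=C\cup Y$ in the first case and $C^\circ=C\setminus Y$ in the second.

*Claim: $w(C\cap Y)<w(C)$ and $w(C^\circ)<w(C)$.*

A node not crossed by $Y$ either contains $Y\cup C$, or lies in one of the four cells determined by $Y$ and $C$. Such a node crosses none of $Y\cup C$, $Y\cap C$ and $Y\setminus C$, and neither does $C$. By the choice of $Y$, none of these three sets is tight. We now apply Lemma B.1.

- Since $Z^c$ supports $Y$, the set $C\cap Y$ is a module of $C$. If it had width $w(C)$, it would be full in $C$. Then $w(Y\cup C)\le w(Y)$, making $Y\cup C$ tight.
- Let $X\subseteq C$. Then $C\cap Y$ is full in $Y$, so $w(C\cup Y)\le w(C)$. Equality would give $C$ a support disjoint from $Y$. Then $Y\cap C$ would be a module of $Y$, and hence tight.
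- Let $X\cap C=\emptyset$. Since $X$ supports $Y^c$, the set $C\setminus Y$ is a module of $C$. If it had width $w(C)$, it would be full in $C$ and would support $C^c$. Then $Y\setminus C$ would be a module of $Y$, and hence tight.

This proves the claim.

Pick $x_0\in X$. The nonempty traces of the nodes of $\mathcal T$ on $Y$ form a decomposition, and so do their nonempty traces on $Y^c\cup\{x_0\}$. Substitute the first for $x_0$ in the second. This gives a decomposition $\mathcal T'$ of $A$. Its nodes are $Y$, the uncrossed nodes of $\mathcal T$, and the sets $C\cap Y$ and $C^\circ$ for crossed $C$.

Let $h\le K$ be the maximum of $k+1$ and the widths of crossed nodes. By the claim, each node of $\mathcal T'$ of width at least $h$ is an uncrossed node of $\mathcal T$. In particular, $\mathcal T'$ has width at most $K$.

Let $U\subsetneq U'$ be a parent–child pair of such nodes in $\mathcal T'$. We show that it is also one in $\mathcal T$. Otherwise a crossed $C$ lies between them. Then $Y\subseteq U'$, and $U$ lies in $Y$ or in $Y^c$. So $C\cap Y$ or $C^\circ$ lies between $U$ and $U'$. It has width less than $h$, so it lies strictly between them, a contradiction. Thus neither $\nu_l$ nor $\varepsilon_l$ increases for $l\ge h$.

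If a crossed node has width $h$, then $\nu_h$ decreases. Otherwise $h=k+1$, and no node from $X$ to $Z$ is crossed. Then $Y$ lies strictly between two consecutive such nodes, so $\varepsilon_h$ decreases. Either case contradicts the choice of $\mathcal T$. ∎

### B.4 Long chains contain tight sets

Tight sets play a role similar to that of the perfect boughs of [7]. Here their existence follows from homogeneity and monadic NIP.

**Lemma B.6.** *There is $L$ with the following property. For every finite $A$ and every chain $X_0\supsetneq\dots\supsetneq X_L$ of subsets of width at most $K$, there are $i<j$ such that $w(X_i)=w(X_j)$ and some set is tight for $(X_j,X_i)$.*

*Proof.* **Step 1: an indiscernible sequence of supports.** Let $\bar w_i$ and $\bar v_i$ list supports of $X_i$ and $X_i^c$, each of size at most $rK^2$. Let $\ell$ be sufficiently large, depending only on $K$ and $R$. For large $L$, Ramsey's theorem gives a subchain, renamed $X_0,\dots,X_{\ell+1}$, in which:

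- $w(X_i)$ is constant, and $w(X_j|X_i)$ has one value $k$ for all $i<j$;
- the lengths of $\bar w_i$ and $\bar v_i$ are constant, and $(\bar w_i\bar v_i)_i$ is indiscernible;
- whether a given coordinate of $\bar w_j\bar v_j$ lies in $X_i$ depends only on the order relation between $i$ and $j$.

For $1\le j\le\ell$, let $\bar e_j$ be the part of $\bar w_j\bar v_j$ in $X_0\setminus X_{\ell+1}$. By the third condition, it lies in $X_{j-1}\setminus X_{j+1}$. The tuples $\bar d_j=\bar w_0\bar v_{\ell+1}\bar e_j$ form an indiscernible sequence.

Apply Lemma B.1(1) to $X_0\cap X_j$ and to $X_{\ell+1}^c\cap X_j^c$. This shows that $\bar d_j$ contains, at coordinates independent of $j$, a support $\bar s_j$ of $X_j$ and a support of $X_j^c$.

For $j<i$, the tuple $\bar w_0\bar e_j$ lies in $X_i^c$. Increasing sequences of these tuples of equal length have the same type over $\bar d_i$, and hence over $X_i$. Also, $X_i$ contains $\bar v_{\ell+1}$. This and the symmetric argument give
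$$(\bar d_j)_{1\le j<i}\text{ is indiscernible over }X_i,\qquad(\bar d_j)_{i<j\le\ell}\text{ is indiscernible over }X_i^c.\tag{1}$$

**Step 2: positions follow the chain.** Extend $(\bar d_j)$ to a $\mathbb Q$-sequence $I$. Delete the finitely many terms whose index is a non-integer position of an element of $A$, and reindex by $\mathbb Q$, keeping the integers fixed. Every position of an element of $A$ is now an integer or an irrational number.

Put $c=r+1$ and $\Omega=(a,b)=(c,\ell+1-c)$. We claim that, for $x\in A\cap N_\Omega$ and $1\le i\le\ell$,
$$x\in X_i\Rightarrow\pi(x)>i-c,\qquad x\notin X_i\Rightarrow\pi(x)<i+c.\tag{2}$$

By (†), the type over $x$ of $r$ increasing terms depends only on how their indices compare with $\pi(x)$. Suppose that $x\in X_i$ and $c<\pi(x)\le i-c$. Since $\pi(x)$ is an integer or irrational, every possible pattern of comparisons is realized by integers in $[1,i-1]$. By (1), all these patterns give the same type. Then $I$ is indiscernible over $x$, a contradiction. The second implication is symmetric.

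**Step 3: the cut.** For $t\in\Omega$, put $Z_t^+=A\cap N_{(t,b)}$ and $Z_t^-=A\cap N_{(a,t)}$. For each of these sets, count the types over $\mathbb U\setminus N_\Omega$ of its $r$-tuples. Both counts are monotone in $t$, and Lemma B.2 bounds them independently of $\ell$. Since $\ell$ is large, both are constant on some interval $[m-c-1,m+c+1]\subseteq\Omega$ with $m$ an integer.

Set $\gamma=m+\frac12$, $i=m-c-1$ and $j=m+c+1$. No element of $A$ has position $\gamma$, so we may define $Y$ by
$$Y=Z_\gamma^+\cup(X_m\setminus N_\Omega),\qquad Y^c=Z_\gamma^-\cup(X_m^c\setminus N_\Omega).$$
By (2), we have $X_j\subseteq Y\subseteq X_{i+1}$, as well as $Z_{m+c}^+\subseteq X_m$ and $Z_{m-c}^-\subseteq X_m^c$.

Given $\bar x\in Y^r$, replace its part in $Z_\gamma^+$ by a tuple from $Z_{m+c}^+$ with the same type over $\mathbb U\setminus N_\Omega$. This is possible by the choice of $m$. Call the result $\bar x^*$. It lies in $Y\cap X_m$, and Lemma B.3(2) for $(\gamma,b)$ gives $\bar x^*\equiv_{Y^c}\bar x$. Symmetrically, each $\bar y\in(Y^c)^r$ has a replacement $\bar y^*$ in $Y^c\cap X_m^c$ with $\bar y^*\equiv_Y\bar y$.

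Now let $\bar x,\bar x'\in Y^r$ have the same type over $X_i^c$. Then $\bar x^*\equiv_{\bar s_i}\bar x'^*$. No entry of these two tuples has a position in $(a,m+c)$, and this interval contains both $i$ and $m$. By (†), $\bar x^*\equiv_{\bar s_m}\bar x'^*$. Since $\bar s_m$ supports $X_m$, the two tuples have the same type over $X_m^c$. For every $\bar y\in(Y^c)^r$ we get
$$\bar x\bar y\equiv\bar x^*\bar y\equiv\bar x^*\bar y^*\equiv\bar x'^*\bar y^*\equiv\bar x'^*\bar y\equiv\bar x'\bar y.$$
So $Y$ is a module of $X_i$. Therefore
$$w(Y)=w(Y|X_i)\le w(X_{i+1}|X_i)=k=w(X_j|X_i),$$
and $Y$ is tight for $(X_j,X_i)$. ∎

Suppose that the chain consists of nodes of a linked decomposition. Then some node is tight for $(X_j,X_i)$. If this node is $X_i$, then $X_j$ is tight too, since $w(X_j)=w(X_i)$. We conclude:

> (‡) For every chain $X_0\supsetneq\dots\supsetneq X_L$ in a linked decomposition of width at most $K$, there are $i<L$ and a node $Y$ such that $X_L\subseteq Y\subsetneq X_i$ and $Y$ is a module of $X_i$.

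### B.5 The well-quasi-order

Fix a wqo $Q$, and a linked decomposition of width at most $K$ for each nonempty finite $A\subseteq R$. A *piece* is a triple $(A,\lambda,X)$, where $\lambda:A\to Q$ and $X$ is a node. We denote it by $X$. Children, inclusions and modules refer to pieces with the same $A$ and $\lambda$.

Put $X\le X'$ if there is an embedding $f:X\to X'$ that weakly increases labels and satisfies, for all $r$-tuples from $X$,
$$\bar x\equiv_{A\setminus X}\bar y\iff f\bar x\equiv_{A'\setminus X'}f\bar y.$$
If a node $Y$ is a module of $X$, the inclusion shows that $Y\le X$. It suffices to prove that the pieces form a wqo, because the roots are pieces.

**Lemma B.7.** *If a set $\mathcal G$ of pieces is a wqo, then so is the set of pieces that are singletons or have both children in $\mathcal G$.*

*Proof.* The singletons form a wqo. Consider a sequence $X_n=Y_n\sqcup Z_n$ with children in $\mathcal G$. Pass to a subsequence in which $(Y_n)$ and $(Z_n)$ are increasing and have constant widths. The embeddings between consecutive terms then induce bijections on the classes of $r$-tuples over the complement. Number the classes compatibly with these bijections.

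The *profile* of an $r$-tuple from $X_n$ records which coordinates lie in $Y_n$, and the class numbers of its nonempty parts in $Y_n$ and $Z_n$, padded by repetition. Tuples with the same profile have the same type over $A_n\setminus X_n$, as one sees by replacing one part at a time.

For each $n$, tabulate the profiles that occur, their types over $\emptyset$, and which of them are equivalent over $A_n\setminus X_n$. There are finitely many tables, so two indices $n<n'$ share one. The union of the composed embeddings $Y_n\to Y_{n'}$ and $Z_n\to Z_{n'}$ preserves profiles. It therefore witnesses $X_n\le X_{n'}$. ∎

Suppose that the set $\mathcal P_0$ of all pieces is not a wqo. We construct sets $\mathcal P_0\supseteq\mathcal P_1\supseteq\cdots$ that are not wqos, and wqos $\mathcal G_0,\mathcal G_1,\dots$, such that
$$\text{every child of a member of }\mathcal P_t\text{ lies in }\mathcal P_t\cup\mathcal G_0\cup\dots\cup\mathcal G_{t-1}.\tag{3}$$

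Given $\mathcal P_t$, choose in it a minimal bad sequence $\mathcal B_t=(X^0,X^1,\dots)$ as in [14]. That is, no $n<n'$ satisfy $X^n\le X^{n'}$, and each $|X^n|$ is least possible given the earlier terms. Let $\mathcal G_t$ consist of the members of $\mathcal P_t$ that are proper modules of a member of $\mathcal B_t$.

The set $\mathcal G_t$ is a wqo. Otherwise it has a bad sequence $(Y^l)$, where $Y^l$ is a proper module of $X^{n_l}$. After dropping initial terms, $n_0$ is the least of the $n_l$. Since $Y^l\le X^{n_l}$, the sequence $X^0,\dots,X^{n_0-1},Y^0,Y^1,\dots$ is bad. This contradicts minimality.

Let $\mathcal P_{t+1}$ consist of the pieces $U$ for which there is $X\in\mathcal B_t$ such that $U\subsetneq X$ and all nodes $Y$ with $U\subseteq Y\subsetneq X$ lie in $\mathcal P_t\setminus\mathcal G_t$. All these nodes $Y$ then lie in $\mathcal P_{t+1}$ as well.

By (3), each child of a member of $\mathcal B_t\cup\mathcal P_{t+1}$ lies in $\mathcal P_{t+1}\cup\mathcal G_0\cup\dots\cup\mathcal G_t$. This gives (3) for $t+1$. It also shows that $\mathcal P_{t+1}$ is not a wqo, since otherwise Lemma B.7 would contradict the badness of $\mathcal B_t$.

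Take $X_L\in\mathcal P_L$. Going backwards, choose $X_t\in\mathcal B_t$ witnessing that $X_{t+1}\in\mathcal P_{t+1}$. For each $i<L$, every node $Y$ with $X_L\subseteq Y\subsetneq X_i$ lies in $\mathcal P_{i+1}\subseteq\mathcal P_i\setminus\mathcal G_i$. Hence no such node is a module of $X_i$. This contradicts (‡), and proves 2⇒3. ∎

## C Proof of Theorem 3.6: from grids to rulers

The implication 3⇒4 is immediate. For 4⇒1, the difficulty is that labels mark single elements and do not say which elements belong to one tuple. We need a configuration that cannot be imitated by mixing entries of different tuples.

A *selection* from a family of tuples of equal length is a tuple whose $\nu$-th entry, for each $\nu$, is the $\nu$-th entry of some member of the family.

**Definition C.1.** A *ruler* consists of a finite tuple $\bar q$ and pairwise distinct tuples $\bar v_n$ $(n\in\mathbb N)$ of equal length such that:

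- **(R1)** for $n_1<\dots<n_l$, the type of $\bar v_{n_1}\dots\bar v_{n_l}$ over $\bar q$ depends only on $l$ and on which differences $n_{s+1}-n_s$ equal $1$;
- **(R2)** if $\bar u$ is a selection from $(\bar v_m)_m$ and $\bar v_n\bar u\equiv_{\bar q}\bar v_0\bar v_1$, then $\bar u=\bar v_{n+1}$.

**Lemma C.2.** *A structure in a finite relational language that has a grid has a ruler, and the entries of the $\bar v_n$ can be taken from the grid.*

*Proof.* Reindex the grid by three consecutive copies of $\mathbb Q$. Call the middle copy *inner* and the others *outer*. Numerical indices below are inner. Let $P$ consist of $\bar p$ and all grid entries having only outer indices. By (G1) and bounded arity, types over $P$ of tuples with inner indices are determined by their types over a fixed finite tuple $\bar q$ from $P$. So we may work over $P$.

We use the following principle for tuples with inner indices.

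> (E) Let $\bar u\equiv_P\bar u'$. Suppose that the $i$-indices of $\bar z$ lie outside the convex hull of the $i$-indices of $\bar u\bar u'$, and likewise for the $j$-indices. Then $\bar u\equiv_{P\bar z}\bar u'$.

Indeed, by (G1) we can move $\bar z$ together with any finite part of $P$ into $P$, keeping $\bar u\bar u'$ fixed.

**Step 1: a minimal column test.** Choose a pair $(S,S')$ of sets of coordinates, minimal under inclusion, such that
$$p_j=\operatorname{tp}(c_{00},\ \bar a_0|_S,\ \bar b_j|_{S'}\,/\,P)$$
is not constant in $j$. Such a pair exists by (G2). The type $p_j$ depends only on the sign of $j$. Call $\bar\beta_j=\bar b_j|_{S'}$ a *column marker*, and call $\bar a_i|_S$ the *column companion* of $c_{ij}$.

*Claim. Let $\bar a'$ be a selection from $(\bar a_i|_S)_i$ and $\bar u$ a selection from $(\bar\beta_j)_j$, and suppose that $c_{00}\bar a'\bar u$ realizes $p_\epsilon$. If $\bar a'$ uses a nonzero index, or $\bar u$ uses two different indices, then $p_\epsilon=p_{-1}=p_1$.*

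Let $\bar z$ consist of $c_{00}$ and the entries of $\bar a'$ with index $0$. Group the entries of $\bar u$ by index. Move the groups one at a time, keeping their order, to obtain a tuple $\bar u^+$ with positive indices.

Each move, say from $j$ to $j'>j$, preserves the type over $P\bar z$. If $0\notin[j,j']$, this follows from (G1). Otherwise, the coordinates of $\bar z$ and of the moving group form a proper subpair of $(S,S')$. By minimality, the group keeps its type over $P\bar z$, and (E) lets us add the other groups.

By (E) we can also add the remaining entries of $\bar a'$. Thus $c_{00}\bar a'\bar u^+$ realizes $p_\epsilon$. In particular, $\bar u^+\equiv_P\bar\beta_1$ and $c_{00}\bar a'\equiv_Pc_{00}\,\bar a_0|_S$. Two more applications of (E) give
$$c_{00}\,\bar a'\,\bar u^+\equiv_Pc_{00}\,\bar a'\,\bar\beta_1\equiv_Pc_{00}\,\bar a_0|_S\,\bar\beta_1.$$
So $p_\epsilon=p_1$. Symmetrically, $p_\epsilon=p_{-1}$. This proves the claim.

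By (G1), the claim transfers to every $c_{ij}$. For selections $\bar a',\bar u$, there are two cases.

- *Equality case: $p_{-1}=p_1\ne p_0$.* If $c_{ij}\bar a'\bar u$ realizes $p_0$, then $\bar a'$ is the column companion and $\bar u=\bar\beta_j$. Put $\eta'=0$.
- *Order case: $p_{-1}\ne p_1$.* If $c_{ij}\bar a'\bar u$ realizes $p_{-1}$ or $p_1$, then $\bar a'$ is the column companion and $\bar u$ is a marker $\bar\beta_{j'}$. When $j'\ne j$, the type determines whether $j'<j$ or $j'>j$. Put $\eta'=\frac12$.

Exchanging the two directions gives *row markers* $\bar\alpha_i$, *row companions*, and a number $\eta\in\{0,\frac12\}$.

**Step 2: a staircase.** For $k\in\mathbb N$, let $\bar u_k$ list
$$e_k=c_{4k-\eta,\;4k+2+\eta'},\qquad\bar\beta_{4k+2},\qquad f_k=c_{4k+4+\eta,\;4k+2-\eta'},\qquad\bar\alpha_{4k+4},$$
together with both companions of $e_k$ and of $f_k$.

Let $k\ge2$, and let $\bar u$ be a selection from $(\bar u_m)_m$ with the same type as $\bar u_k$ over $P\bar u_{k-2}\bar u_{k-1}$. We show that $\bar u=\bar u_k$ by four tests. By Step 1, each test forces the companion involved to be correct, and forces the marker involved to have a single index. In an order case, marker indices are integers and cell indices are not, so they never coincide.

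1. The first entry is some $e_m$. In the equality case, the row test against $\bar\alpha_{4k}$ gives $m=k$. In the order case, the tests against $\bar\alpha_{4k-4}$ and $\bar\alpha_{4k}$ give $4k-4<4m-\frac12<4k$, so again $m=k$.
2. The column test against $e_k$, and in the order case also against $e_{k-1}$, forces the column marker to be $\bar\beta_{4k+2}$.
3. The column test against $\bar\beta_{4k+2}$, and in the order case also against $\bar\beta_{4k-2}$, forces the second cell to be $f_k$.
4. The row test against $f_k$, and in the order case also against $f_{k-1}$, forces the row marker to be $\bar\alpha_{4k+4}$.

These tests also fix all four companions, so $\bar u=\bar u_k$.

Put $\bar v_n=\bar u_{2n}\bar u_{2n+1}$. The indices in $\bar u_k$ are those in $\bar u_0$ translated by $4k$, and they all precede the indices in $\bar u_{k+2}$. So (G1) gives (R1). Two applications of the preceding argument give (R2).

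Finally, suppose that $e_k=e_m$ with $k<m$. By (G1), $c_{ij}=c_{i'j'}$ whenever $i<i'$ and $j<j'$, so all the $c_{ij}$ are equal. Then (G1) contradicts (G2). Hence the $\bar v_n$ are distinct. ∎

**Proof of 4⇒1.** Given a grid, take a ruler. Let $A_n$ consist of the entries of $\bar q,\bar v_0,\dots,\bar v_n$. Label each element by four sets: the coordinates at which it occurs in $\bar q$, in $\bar v_0$, in $\bar v_n$, and in some $\bar v_m$ with $m\le n$. This uses finitely many labels.

A label-preserving embedding $A_n\to A_{n'}$ fixes $\bar q$ and $\bar v_0$. By (R2), it then fixes $\bar v_1,\dots,\bar v_n$. It also sends $\bar v_n$ to $\bar v_{n'}$, so $n=n'$. Thus the $A_n$ form an infinite antichain. ∎

## D Proofs for Section 4

We give systems a finite control, coded by which of several variables equal $\mathtt{undef}$. This needs one sort with at least two elements, as all the models used below have.

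### D.1 Termination

Let $T$ be locally finite with no $F$-grid, and suppose that backward search runs forever. Then for each $n$, some configuration over a model of $T$ satisfies $\phi_n$ and no $\phi_j$ with $j<n$. State formulae are existential, so we may shrink its artifact sorts to finite sets.

By local finiteness, infinitely many of these configurations give the variables $\bar x$ the same type. Keep only those, and realize that type by $\bar p$ in a countable model $M$ of $T^*$.

The type of all the data in one configuration is expressed by a conjunction of literals $\theta(\bar x,\bar y)$. This conjunction is $T^*$-satisfiable, and $\exists\bar y\,\theta$ is $T^*$-equivalent to a quantifier-free formula. Hence $M\models\exists\bar y\,\theta(\bar p,\bar y)$. So we may take all the configurations over $M$, with $\bar x=\bar p$.

Let $R$ be the set of $F$-records of $M$. Give it a predicate for each list in $F$, and the relations defined by $\Sigma$-atoms in the components of records and in $\bar p$. Functions are unary and $T$ is locally finite, so finitely many relations suffice. The extension argument just given, applied back and forth, shows that $R$ is homogeneous. A grid in $R$ would be an $F$-grid. So $R$ admits wqo by Theorem 3.6.

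Represent a configuration by the finite set of records that it stores. Label each record by the vector of its multiplicities in the artifact relations. These vectors form a wqo by Dickson's lemma. Hence, for some $j<n$, the $j$-th labelled set embeds in the $n$-th. This embedding lifts to injections of the artifact sorts that preserve all literals. So the $n$-th configuration satisfies $\phi_j$, a contradiction. This proves the "if" direction of (a). ∎

### D.2 Undecidability from a grid

Take an $F$-grid over $\bar p$. Call a record *blank* if all its components are $\mathtt{undef}$. By (G1) and (G2), no $c_{ij}$ is blank. Blank coordinates of the $\bar a_i,\bar b_j$ can be deleted, since constants name them.

Equip the records with equality, the predicates for the lists in $F$, and the two relations defined over $\bar p$ by atoms witnessing (G2). This structure has a finite language and a grid. By Lemma C.2, it has a ruler whose tuples $\bar v_n$ have no blank entries. Below, types refer to this language, and $r\ge2$ bounds its arities.

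Given a deterministic two-counter machine, we construct a program that uses the ruler as a counter. Paths are used similarly in [12, 13]. The program has finitely many registers, and a set $U_\nu$ for each coordinate $\nu$ of the ruler. A failed check blocks the run.

The program first guesses values for $\bar p$, and tuples $\bar q',\bar w_0$ with the same type as $\bar q,\bar v_0$. It inserts the entries of $\bar w_0$ into the sets $U_\nu$. It then maintains the following invariant.

> The tuples $\bar q',\bar w_0,\dots,\bar w_n$ chosen so far have the same type as $\bar q,\bar v_0,\dots,\bar v_n$. The set $U_\nu$ consists of the $\nu$-th entries of $\bar w_0,\dots,\bar w_n$. Registers hold the parameters, $\bar w_0$ and $\bar w_n$.

A *pointer* is a tuple of registers holding some $\bar w_m$. The $\bar w_m$ are distinct, so pointers can be compared with each other and with the two ends. To advance a pointer with $m<n$, the program reads one element from each $U_\nu$, obtaining $\bar u$. It checks that $\bar q'\bar w_m\bar u$ has the type of $\bar q\bar v_0\bar v_1$. By the invariant and (R2), exactly $\bar u=\bar w_{m+1}$ passes. By scanning from $\bar w_0$, the program can also move a pointer back, and test order and adjacency of pointers.

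To extend the stored sequence, the program guesses $\bar w_{n+1}$. With nested scans it visits all $m_1<\dots<m_l\le n$ with $0\le l<r$. For each, it checks that $\bar q'\bar w_{m_1}\dots\bar w_{m_l}\bar w_{n+1}$ has the type prescribed by (R1). These types form a finite table that does not depend on the machine. It then inserts the entries of $\bar w_{n+1}$. Atoms have at most $r$ arguments, so the invariant is preserved.

Represent the two counters by pointers, and extend the sequence before each simulated instruction. Every run, over every model, follows the computation of the machine until it blocks. In the model containing the ruler, some run follows the entire computation.

The program is an $F$-RAS. Its registers are variables. Each $U_\nu$ is an artifact relation whose unused entries are blank: reading selects a non-blank entry, and inserting overwrites a blank one. If the machine halts, the halting state is reached with sufficiently large finite artifact sorts. That run depends on finitely many literals, so by Assumption 2.1 it also exists over a DB instance. Thus the system is unsafe if and only if the machine halts. This proves (b). ∎

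**Proof of Corollary 4.3.** By Theorem 3.6 and Lemma C.2, $R$ has a ruler. Implement the program above as a Petri net with data $R$. Use one place for each control state, each register and each $U_\nu$. A read consumes a token and puts it back.

If the machine halts, the halting place can be marked, all runs are finite, and the number of tokens is bounded. If it does not halt, the halting place cannot be marked, and there is an infinite run with unboundedly many tokens. So all three problems are undecidable. ∎

### D.3 Theories that are not locally finite

View a model as a directed graph with edges $x\to f(x)$. Suppose that the finite distances in these graphs are bounded over all models of $T$. Then the sets reachable from one element have bounded size, and so have finitely many isomorphism types as pointed algebras. It follows that $T$ is locally finite. Hence, if $T$ is not locally finite, its models contain shortest paths of every length. These distances are unchanged when a model is extended to a model of $T^*$.

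**The "only if" direction of (a).** If there is an $F$-grid, then (b) and the correctness of backward search show that the search cannot always terminate.

Suppose that $T$ is not locally finite. Take a system without artifact relations that holds a current element and a target element, with their sorts recorded in the control. A transition applies a function symbol to the current element. A state is unsafe when the two elements are equal. Let the initial control state be an additional one, safe and without transitions.

Then $\iota\wedge\phi_n$ is never satisfiable. A pair at distance exactly $n$ satisfies $\phi_n$ and no earlier $\phi_j$. So backward search diverges. ∎

**Proof of (c).** For each function symbol $f$, use an artifact relation to store a set $U_f$ of non-$\mathtt{undef}$ elements of its source sort. In a first phase, the system inserts arbitrary elements. Each insertion into $U_f$ also deletes that element from the other sets, by a bulk update. The sets are therefore disjoint, and define a partial function $\mathrm{next}(x)=f(x)$ for $x\in U_f$.

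In a second phase the sets stay fixed. The system guesses $w_0$ and runs the simulation of D.2 on $w_0,\mathrm{next}(w_0),\dots$, keeping the sorts of its pointers in the control. At each extension, it scans the earlier elements to check that the new one differs from all of them.

Every run is again faithful. Models of $T$ have arbitrarily long simple paths, and so have such paths avoiding the finitely many $\mathtt{undef}$ values. Hence every halting computation can be simulated, over a DB instance by Assumption 2.1. ∎

**Proof of Corollary 4.2.** Both theories satisfy Assumption 2.1 [4, Section 3.2]. In the models below, all functions fix $\mathtt{undef}$.

If condition 1 fails, let $t$ be the term along a cycle. Interpret every sort as $\mathbb N\cup\{\mathtt{undef}\}$, and every function as the successor. In this model the iterates of $t$ on $0$ are distinct. So the second phase of the proof of (c) works with $\mathrm{next}=t$, and needs no artifact relations.

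If condition 2 fails, two columns of a record give the terms $u,v$ of Proposition 3.3.

If condition 3 fails, let $t$ be a shortest path from a sort in $F$ to a sort with two outgoing edges $f,g$. Interpret every sort as $\mathbb N^2\cup\{\mathtt{undef}\}$. Put $f(i,j)=(i,0)$ and $g(i,j)=(0,j)$, and let all other functions be the identity. Proposition 3.3 applies to $c_{ij}=(i,j)$, $u=f\circ t$ and $v=g\circ t$. In this case and the previous one, safety is undecidable by Theorem 4.1(b).

If all three conditions hold, $T$ is locally finite, and one of any two terms on a stored sort factors through the other. Proposition 3.3 then excludes a grid, and backward search terminates by Theorem 4.1(a). ∎
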